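\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Controllability from thick sets]{Controllability of the Schr\"odinger equation in the plane from rough thick sets}
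\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Controllability, Schr\"odinger equation, thick sets, Kakeya sets}

\begin{abstract}
We characterize the control sets of the free Schr\"odinger equation in $\RR^2$ among all measurable sets whose modulus of continuity in the mean is $O((\log\log 1/r)^{-1-\delta})$. Such a set gives controllability, in any time, if and only if it is thick. It need not be periodic, satisfy the geometric control condition, or have an interior point. We also show that thickness alone fails to be sufficient in the plane over a field of Laurent series, even for sets of density close to one and arbitrarily long times. The first result combines a Luzin--Privalov argument in complex time with weighted orthogonality and a Kakeya estimate. The second rests on a random Kakeya construction.
\end{abstract}

\maketitle

\section{Controllability of the Schr\"odinger equation in $\RR^2$}

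Let $S\subset\RR^2$ be measurable. We study the system
\begin{equation}\label{eq:control}
 i\partial_t u+\Delta u=\one_S f\quad\text{in }[0,T]\times\RR^2,
 \qquad u(0)=u_0\in L^2(\RR^2).
\end{equation}

\begin{definition}
System \eqref{eq:control} is \emph{controllable in time $T$} if every initial state can be steered to every state in $L^2(\RR^2)$ at time $T$ by some $f\in L^2((0,T)\times S)$. The set $S$ is \emph{thick} if $\inf_x|S\cap B_L(x)|>0$ for some $L>0$. Its \emph{modulus of continuity in the mean} is
\[
 \varpi_S(r)=\sup_{x\in\RR^2}\ \sup_{|y|\le r}\ \big|\big(S\,\triangle\,(S+y)\big)\cap B_1(x)\big|.
\]
\end{definition}

The main result of this paper is the following characterization.

\begin{theorem}\label{thm:main}
Suppose that, for some $\delta>0$,
\begin{equation}\label{eq:modulus}
 \varpi_S(r)=O\big((\log\log \tfrac1r)^{-1-\delta}\big)\qquad\text{as }r\to0 .
\end{equation}
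Then the following are equivalent:
\begin{enumerate}
\item[(i)] $S$ is thick;
\item[(ii)] \eqref{eq:control} is controllable in some time $T>0$;
\item[(iii)] \eqref{eq:control} is controllable in every time $T>0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
Controllability passes to supersets, so it suffices that $S$ contain a thick set with \eqref{eq:modulus}. For example, fix a compact set $E$ of positive measure that satisfies \eqref{eq:modulus}, and place a congruent copy of $E$ anywhere in each square of a large grid. The union is a control set for every $T>0$. One may take for $E$ a disc. One may also take the product of two Smith--Volterra--Cantor sets, and then the control set is closed and nowhere dense.
\end{remark}

We now place Theorem~\ref{thm:main} in context. The heat equation in $\RR^d$ is null-controllable precisely from thick sets \cite{EV,WWZZ}, while the wave equation is governed by the geometric control condition (GCC) \cite{BJ}. For the Schr\"odinger equation, thickness is necessary in all dimensions and sufficient for $d=1$ \cite{MPS,HWW}.

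For $d\ge2$, T\"aufer \cite{Tau} proved that nonempty periodic open sets give controllability in any time; see also Wunsch \cite{Wun}. He suggested that the Schr\"odinger equation may be closer to the heat equation than to the wave equation, and asked for the class of all control sets. Le Balc'h and Martin \cite{LBM} treated periodic measurable sets in the plane. Both results rest on Floquet theory.

Without periodicity, Le Balc'h and Yu \cite{LBY} considered sets that are thick at a scale shrinking at infinity. Green and Kleinhenz \cite{GK} proved observability in large time from uniformly continuous weights under a ``comb GCC''. They asked whether every uniformly continuous, relatively dense weight is observable \cite[Question~1]{GK}. Such a weight is bounded below on a disc of fixed radius in every large square, so Remark~\ref{rem:examples} answers their question in the plane, for every $T>0$.

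The main difficulty in Theorem~\ref{thm:main} is the roughness of $S$. The related problem of rough damping for waves on the two-dimensional torus was recently solved by Jaye and Sethi \cite{JS} under $H^{1/2}$ regularity.

Together with \cite{EV,WWZZ}, Theorem~\ref{thm:main} confirms the suggestion of \cite{Tau} in the following form.

\begin{corollary}
Among planar sets satisfying \eqref{eq:modulus}, the heat equation and the Schr\"odinger equation are null-controllable from exactly the same sets.
\end{corollary}

It is natural to ask whether \eqref{eq:modulus} can be dropped. We answer this in a standard model of Euclidean Fourier analysis. Let $\KK=\FF_q((X^{-1}))$ with $q$ odd, and let $\oo\subset\KK$ be the open unit ball, of measure one. The Schr\"odinger group $U(t)$, $t\in\KK$, on $L^2(\KK^2)$ is the Fourier multiplier with phase $t(\xi_1^2+\xi_2^2)$; details are in Section~\ref{sec:charp}. For $q\equiv3\bmod4$ this quadratic form is anisotropic, as it is over $\RR$.

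\begin{theorem}\label{thm:charp}
For every $\varepsilon>0$ there is an open set $S\subset\KK^2$ such that $|S\cap(x+\oo^2)|\ge1-\varepsilon$ for all $x\in\KK^2$, and such that for every ball $I\subset\KK$
\[
 \inf_{\|u_0\|_{L^2}=1}\ \int_I\|U(t)u_0\|_{L^2(S)}^2\dd t=0 .
\]
Moreover, $S$ can be chosen with $\varpi_S(r)\to0$ as $r\to0$.
\end{theorem}

Thus a proof that all thick sets in $\RR^2$ are control sets would have to use a property of $\RR$ that $\KK$ lacks.

Our results fall short of a full answer to the question of \cite{Tau}. We do not decide whether \eqref{eq:modulus} can be removed in $\RR^2$; the construction for Theorem~\ref{thm:charp} uses finite additive subgroups and does not transfer. We do not treat $d\ge3$. Theorem~\ref{thm:main} also does not contain \cite{LBM}, since a periodic set may violate \eqref{eq:modulus}.

\section{Proofs}

Write $u(t)=\e^{it\Delta}u_0$, $D=-i\nabla$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\cdot\|=\|\cdot\|_{L^2(\RR^2)}$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. Constants in $\lesssim$ depend only on fixed cutoff functions, unless a subscript says otherwise.

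Fix a radial $\varphi\in C_c^\infty(B_2)$ with $\varphi=1$ on $B_1$, and let $P_j=\varphi(D/2^j)-\varphi(D/2^{j-1})$. For finite $J\subset\NN$ put
\[
 \varepsilon_J(a)=\Big\|\Big(\sum_{j\in J}|P_ja|^2\Big)^{1/2}\Big\|_{\ul},
 \qquad\text{where }\ \|g\|_{\ul}=\sup_x\|g\|_{L^2(B_1(x))}.
\]
We prove the following more general statement.

\begin{theorem}\label{thm:weight}
Let $a\colon\RR^2\to[0,1]$ be measurable, with average at least $\gamma>0$ over every disc of some fixed radius. Suppose that $\NN$ is a disjoint union of finite sets $J_m$ with
\begin{equation}\label{eq:R}
 \sum_m\varepsilon_{J_m}(a)\sqrt{\log(1+\#J_m)}<\infty .
\end{equation}
Then for every $T>0$ there is $C>0$ such that for all $u_0\in L^2(\RR^2)$
\begin{equation}\label{eq:obs}
 \|u_0\|^2\le C\,\cO(u),\qquad \cO(u):=\int_0^T\!\!\int_{\RR^2}a|u|^2\dd x\dd t .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
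The implication (ii)$\Rightarrow$(i) is in \cite{MPS,HWW,Tau}, and (iii)$\Rightarrow$(ii) is trivial. By the Hilbert uniqueness method \cite{Lions}, controllability is equivalent to \eqref{eq:obs} with $a=\one_S$. So it remains to check \eqref{eq:R}.

The triangle inequality gives $\|a(\cdot-y)-a\|_{\ul}\lesssim(1+|y|/r)\varpi_S(r)^{1/2}$. Hence $g=a-\varphi(D/2^{n-2})a$ satisfies $\|g\|_{\ul}\lesssim\varpi_S(2^{-n})^{1/2}$, and $P_ja=P_jg$ for $j\ge n$. Moreover $\varepsilon_J(g)\lesssim\|g\|_{\ul}$: use Plancherel for $g\one_{B_2(x)}$ and the decay of the kernel of $P_j$ for the rest. Take $J_m=\{j:2^{2^m}\le j<2^{2^{m+1}}\}$ for $m\geq1$ and $J_0=\{1,2,3\}$. The $m$-th term of \eqref{eq:R} is then $O(2^{-m\delta/2})$.
\end{proof}

We make some normalizations for the proof of Theorem~\ref{thm:weight}. Replacing $(a,T)$ by $(a(2^R\,\cdot),4^{-R}T)$ with $R\in\NN$ preserves both \eqref{eq:R} and \eqref{eq:obs}. So we may assume that the averages of $a$ over discs of radius $\ell$ are at least $\gamma$, where $\ell\le1$ is a small number depending on $\gamma$, fixed in the proof of Proposition~\ref{prop:arc}. We may also assume that $T\le1$ and, by density, that $u_0$ has compact spectrum.

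The proof rests on a dichotomy. Where a single wave packet carries a definite share of the local mass, we observe it using analyticity in time (Section~\ref{sec:dominant}). Otherwise many packets overlap, and $|u|^2$ hardly correlates with the oscillating part of $a$ (Sections~\ref{sec:orth} and~\ref{sec:scales}).

\subsection{Dominant wave packets}\label{sec:dominant}

The first lemma is a quantitative form of the Luzin--Privalov uniqueness argument. Uniqueness theorems based on the one-sided time spectrum were used for Schr\"odinger observability on tori by Burq and Zhu \cite{BZhu}.

We need the following fact. For compact $F\subset[0,1]$ let
\[
 \Omega_F=\{\tau-is:\ \tau\in\RR,\ \dist(\tau,F)<s<3\}\subset\CC .
\]
These are Lipschitz domains with uniform constants, and $-2i\in\Omega_F$ has distance at least $1/2$ from the boundary. On such domains harmonic measure and arc length are $A_\infty$-equivalent, with uniform constants (Lavrentiev; see \cite{Dah,JK}). In particular, the harmonic measure of $F$ in $\Omega_F$ at $-2i$ has a positive lower bound that depends only on a lower bound for $|F|$.

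\begin{lemma}\label{lem:privalov}
Let $\theta\in C_c^\infty(\RR^2)$ and $\kappa,\gamma_0>0$. There is $\delta>0$ with the following property. Let $v(t)=\e^{it\Delta}v_0$, where $v_0\in L^2$ has compact spectrum. Let $G\subset[0,1]$ have measure at least $\kappa$, and let $b\colon G\times B_1\to[0,1]$ be measurable. Suppose that for all $t\in G$
\[
 \int_{B_1}b(t,y)\dd y\ge\gamma_0,\qquad
 \int\frac{|v(t,y)|^2}{\langle y\rangle^{4}}\dd y\le1,\qquad
 \int\frac{|\theta(D)v(t,y)|^2}{\langle y\rangle^{8}}\dd y\ge\kappa .
\]
Then $\int_G\int_{B_1}b|v|^2\dd y\dd t\ge\delta$.
\end{lemma}

\begin{proof}
Suppose that the last integral is at most a small number $\delta$. The function $v(\zeta,y)=(\e^{i\zeta\Delta}v_0)(y)$ is entire in $\zeta$. For $|\tau-t|\le s\le3$ we have $v(\tau-is)=\e^{(s+i(\tau-t))\Delta}v(t)$, and the kernel of this operator is bounded by $(4\pi s)^{-1}\e^{-|y|^2/8s}$. Put
\[
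 v^*(t,y)=\sup_{|\tau-t|\le s\le3}|v(\tau-is,y)| .
\]
For $t\in G$ and $y\in B_1$ we get $v^*(t,y)\lesssim1+\mathcal M(\one_{B_2}v(t))(y)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Thus $\int_{B_1}v^*(t,y)^2\dd y\lesssim1$ for $t\in G$.

The set $\{b\ge\gamma_0/2\pi\}$ has measure at least $\kappa\gamma_0/2$. By Chebyshev's inequality there is $K=K(\kappa,\gamma_0)\geq1$ such that, for small $\delta$,
\[
 Z=\{(t,y)\in G\times B_1:\ v^*(t,y)\le K,\ |v(t,y)|\le\delta^{1/4}\}
\]
has measure at least $\kappa\gamma_0/4$. So there is $Y\subset B_1$ with $|Y|\ge\kappa\gamma_0/8$ such that, for each $y\in Y$, the section $\{t:(t,y)\in Z\}$ contains a compact set $F$ with $|F|\ge\kappa\gamma_0/(16\pi)$. We have $|v(\cdot,y)|\le K$ on $\Omega_F$ and $|v(\cdot,y)|\le\delta^{1/4}$ on $F$. By the two-constants theorem, $f=v(-2i,\cdot)$ satisfies
\begin{equation}\label{eq:small}
 |f|\le K\delta^{\alpha}\quad\text{on }Y,\qquad\alpha=\alpha(\kappa,\gamma_0)>0 .
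\end{equation}
For $t\in G$ we have $f=\e^{(2-it)\Delta}v(t)$. Hence $f$ is entire on $\CC^2$, with $|f(y+iy')|\lesssim\langle y\rangle^2\e^{C|y'|^2}$.

If the lemma were false, we would obtain such functions $f_k$ with $\delta_k\to0$. A subsequence converges locally uniformly on $\CC^2$. By \eqref{eq:small} the limit vanishes on a subset of $\RR^2$ of positive measure, so it is zero. For $t_k\in G_k$, the function $\theta(D)v_k(t_k)=\theta(D)\e^{-(2-it_k)\Delta}f_k$ is the convolution of $f_k$ with a kernel from a bounded subset of the Schwartz space. It therefore tends to zero pointwise and is $O(\langle y\rangle^2)$. By dominated convergence, this contradicts the third hypothesis.
\end{proof}

Let $\theta\in C_c^\infty(\RR^2)$ and let $\{\xi_n\}\subset\RR^2$ be a finite $1$-separated set. With $w=\langle\cdot\rangle^{-8}$, define
\[
 u_n=\theta(D-\xi_n)u,\qquad A_n(t,\cdot)=|u_n(t)|^2*w,\qquad
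 \Gamma(u)=\int_0^T\!\!\int\max_nA_n\dd x\dd t .
\]
Then $\sum_n\int A_n\dd x\lesssim\|u_0\|^2$. By Galilean invariance $u=\e^{i(\xi_n\cdot x-|\xi_n|^2t)}v_n(t,x-2t\xi_n)$ with a free solution $v_n$, and
\begin{equation}\label{eq:galilei}
 u_n=\e^{i(\xi_n\cdot x-|\xi_n|^2t)}V_n(t,x-2t\xi_n),\qquad V_n=\theta(D)v_n .
\end{equation}
Each derivative of $V_n$ in $t$ or $x$ is the spatial convolution of $V_n$ with a fixed Schwartz function. Also $|\nabla^k w|\lesssim w$ and $w*w\lesssim w$. So, for derivatives of bounded order,
\begin{equation}\label{eq:A}
\begin{gathered}
 |(\partial_t^l\nabla^k V_n)(t,x-2t\xi_n)|^2\lesssim A_n(t,x),\\
 |\nabla^k A_n|+|\nabla^k(\partial_t+2\xi_n\cdot\nabla)A_n|\lesssim A_n .
\end{gathered}
\end{equation}
In particular $A_n(t,y+2t\xi_n)\approx A_n(0,y)$ for $0\le t\le1$.

\begin{proposition}\label{prop:dominant}
For every $\eta>0$ there is $C=C(\eta,\theta,\gamma,\ell)$ such that
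\[
 \Gamma(u)\le\eta\|u_0\|^2+C\,\cO(u).
\]
\end{proposition}

\begin{proof}
Let $M=|u|^2*\langle\cdot\rangle^{-4}+\sum_nA_n$, so that $\int M\dd x\lesssim\|u_0\|^2$. For small $\kappa>0$ let $G_{n,y}$ be the set of $t\in[0,T]$ such that $A_n\ge\kappa M$ at the point $(t,y+2t\xi_n)$. Then
\[
 \Gamma(u)\lesssim\kappa\|u_0\|^2+\sum_n\int|G_{n,y}|\,A_n(0,y)\dd y .
\]
The pairs $(n,y)$ with $|G_{n,y}|<\kappa$ contribute $O(\kappa)\|u_0\|^2$.

Take any other pair with $A_n(0,y)>0$. For $t\in G_{n,y}$ we have $M(t,y+2t\xi_n)\lesssim A_n(0,y)/\kappa$. We may therefore apply Lemma~\ref{lem:privalov}, with a constant multiple of $\kappa$ in place of $\kappa$, to
\[
 v(t,z)=c\sqrt{\kappa/A_n(0,y)}\;v_n(t,y+z),\qquad b(t,z)=a(y+2t\xi_n+z),
\]
where $c>0$ is a small constant and $\gamma_0=\pi\ell^2\gamma$. This gives
\[
 A_n(0,y)\le C\int_{G_{n,y}}\int_{B_1}(a|u|^2)(t,y+2t\xi_n+z)\dd z\dd t .
\]
Integrate in $y$ and sum over $n$. At each point $(t,x)$, at most $1/\kappa$ of the nonzero $A_n$ satisfy $A_n\ge\kappa M$. So the result is at most $C\pi\kappa^{-1}\cO(u)$. Finally take $\kappa$ small in terms of $\eta$.
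\end{proof}

\subsection{Weighted orthogonality on an arc}\label{sec:orth}

In this subsection and the next, $\lambda\ge100$ and $u_0$ has spectrum in
\begin{equation}\label{eq:arc}
 \{\xi:\ \big||\xi|-\lambda\big|\le1,\ \xi_1>0,\ |\xi_2|\le\lambda/100\}.
\end{equation}
The indices $n,n'$ are integers in $[-\lambda/50,\lambda/50]$, and $\xi_n=(\sqrt{\lambda^2-n^2},n)$. The first coordinate of $\xi_n$ is a $\frac1{49}$-Lipschitz function of $n$. Choose $\beta\in C_c^\infty(-1,1)$ whose integer translates sum to one, and $\tilde\beta\in C_c^\infty(\RR)$ equal to one on $[-2,2]$. Put $\theta(\xi)=\tilde\beta(\xi_1)\beta(\xi_2)$. Then $u=\sum_nu_n$, and $u_n$ has spectrum in $\xi_n+[-2,2]\times[-1,1]$.

Fix a nonzero $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$, and put
\[
 \tau_0=\int\chi,\quad\rho=\int\chi|u|^2\dd t,\quad
 F_{nn'}=\int\chi\,u_n\overline{u_{n'}}\dd t,\quad I_n=\int_{\supp\chi}A_n\dd t .
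\]
The last three are functions of $x$ only. Let $\bar a(x)\geq\gamma$ be the average of $a$ over $B_\ell(x)$. Put $h=a-\bar a$ and $h_j=P_jh$. Then $\|h_j\|_\infty\lesssim1$ and $\varepsilon_J(h)\le2\varepsilon_J(a)$.

For $j\ge10$ let $\cD_j$ be the partition of the index set by the dyadic intervals of length $2^{j-5}$. For $c\in\cD_j$ put
\[
 c^\sharp=\{n':2^{j-3}\le\dist(n',c)\le2^{j+2}\},\qquad
 c^*=\{n':\dist(n',c)\le2^{j+2}\}.
\]
A set of indices used as a subscript denotes summation, as in $I_c=\sum_{n\in c}I_n$. Let $F_c=\sum_{n\in c,\,n'\in c^\sharp}F_{nn'}$. For $n\in c$ and $n'\in c^\sharp$ define the commuting operators
\[
 X_{nn'}=\partial_2-i(n-n'),\qquad Y_{nn'}=2^{-j}(\xi_n+\xi_{n'})\cdot\nabla .
\]

The next lemma is a weighted version of the biorthogonality of Fefferman, Zygmund and C\'ordoba \cite{Fef,Zyg,Cor}. Intervals $c$ with $F_c=0$ are ignored in it.

\begin{lemma}\label{lem:orth}
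Let $j\ge10$ and $\Lambda\ge1$. Let $\sigma$ be positive and locally Lipschitz, with $|\nabla\sigma|\lesssim\sigma$. For $c\in\cD_j$ let $\sigma_c$ be smooth, with $0<\sigma_c\le\sigma$ and
\begin{equation}\label{eq:weights}
 |\nabla\sigma_c|\lesssim\sigma_c,\qquad
 |Y_{nn'}\sigma_c|+|\nabla Y_{nn'}\sigma_c|\lesssim\Lambda\sigma_c\qquad(n\in c,\ n'\in c^\sharp).
\end{equation}
Then, with $C_0$ independent of $\chi$, $\ell$ and $\Lambda$,
\[
 \Big|\int h_j\rho\Big|\le C_\chi\Lambda\Big(\int|h_j|^2\sigma\Big)^{1/2}
 \Big(\sum_{c\in\cD_j}\int\frac{I_cI_{c^\sharp}}{\sigma_c}\Big)^{1/2}+C_02^{-j}\tau_0\|u_0\|^2 .
\]
\end{lemma}

\begin{proof}
\emph{1. Localization in frequency.}
On the spectrum of $F_{nn'}$ we have $|k_2-(n-n')|\le2$ and $|k_1|\le|n-n'|/49+4$. If $n\in c$ and this spectrum meets $\{2^{j-1}\le|k|\le2^{j+1}\}$, then $n'\in c^\sharp$. Hence $\int h_j\rho=\int h_jf$ with $f=\sum_cF_c$. Choose an even $p\in C_c^\infty(\RR^2;[0,1])$, independent of $j$, that is supported in $\{|k_1|\le|k_2|,\ |k_2|\ge2^{-5}\}$ and equals one on $\{|k_1|\le|k_2|/2,\ 2^{-4}\le|k_2|\le8\}$. Then $\Pi=p(D/2^j)$ satisfies $\Pi f=f$.

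\emph{2. Localization in the size of the weights.}
For $l\in\ZZ$ let $\psi_l=(1-|\log_2\sigma-l|)_+$. Then $\sum_l\psi_l=1$ and $\sum_l|\psi_l(x)-\psi_l(y)|\lesssim|x-y|$. Let $\omega\colon\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
 \omega_{c,l}=\omega(\log_2\sigma_c-l),\qquad G_l=\sum_c\omega_{c,l}F_c .
\]
Since $\sigma_c\le\sigma$, we have $G_l=f$ on $\supp\psi_l$. Therefore
\[
 \int h_jf=\sum_l\int\psi_l(\Pi h_j)G_l
 =\sum_l\int\psi_lh_j\,\Pi G_l+\sum_l\int([\psi_l,\Pi]h_j)\,G_l .
\]
We have $\sum_l|[\psi_l,\Pi]h_j|\lesssim2^{-j}$ and $|G_l|\le\sum_c|F_c|$. Moreover
\[
 \sum_c\int|F_c|\le\int\chi\sum_c\|u_c\|\,\|u_{c^\sharp}\|\dd t\lesssim\tau_0\|u_0\|^2 .
\]
So the commutators give the last term of the lemma. Since $\sum_l2^l\psi_l^2\lesssim\sigma$, by Cauchy--Schwarz it remains to show that
\begin{equation}\label{eq:Gl}
 \sum_l2^{-l}\|\Pi G_l\|^2\lesssim_\chi\Lambda^2\sum_c\int\frac{I_cI_{c^\sharp}}{\sigma_c}.
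\end{equation}

\emph{3. Orthogonality.}
The symbol of $(1+X_{nn'})(1+Y_{nn'})$ has squared modulus
\[
 m_{nn'}(k)=\big(1+(k_2-n+n')^2\big)\big(1+4^{-j}((\xi_n+\xi_{n'})\cdot k)^2\big).
\]
Fix $k\in2^j\supp p$. For fixed $n-n'$, the quantity $(\xi_n+\xi_{n'})\cdot k$ is monotone in $n$, with steps of size at least $|k_2|\ge2^{j-5}$. Thus $\sum_{n,n'}m_{nn'}(k)^{-1}\lesssim1$. Plancherel and Cauchy--Schwarz give
\begin{equation}\label{eq:plancherel}
 \|\Pi G_l\|^2\lesssim\sum_c\sum_{n\in c,\,n'\in c^\sharp}
 \big\|(1+X_{nn'})(1+Y_{nn'})(\omega_{c,l}F_{nn'})\big\|^2 .
\end{equation}

By \eqref{eq:galilei}, $u_n\overline{u_{n'}}$ is $\e^{i(\xi_n-\xi_{n'})\cdot x}$ times a product of translates of $V_n$ and $\overline{V_{n'}}$. The exponential is annihilated by $X_{nn'}$ and by $L=\partial_t+(\xi_n+\xi_{n'})\cdot\nabla$. On the translate of $V_n$, the operator $L$ acts as $\partial_tV_n+(\xi_{n'}-\xi_n)\cdot\nabla V_n$, and similarly on that of $V_{n'}$. Integration by parts in $t$ gives
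\[
 2^jY_{nn'}F_{nn'}=\int\chi\,L(u_n\overline{u_{n'}})\dd t+\int\chi'\,u_n\overline{u_{n'}}\dd t .
\]
Since $|\xi_n-\xi_{n'}|\lesssim2^j$, we obtain from \eqref{eq:A} that
\[
 |X_{nn'}^rY_{nn'}^sF_{nn'}|\lesssim_\chi\sqrt{I_nI_{n'}}\qquad\text{for }r,s\in\{0,1\}.
\]
By \eqref{eq:weights} and the product rule, each term of \eqref{eq:plancherel} is at most $C_\chi\Lambda^2\int_{\{\sigma_c\le2^{l+2}\}}I_nI_{n'}$. Multiplying by $2^{-l}$ and summing gives \eqref{eq:Gl}.
\end{proof}

\subsection{The cost of many scales}\label{sec:scales}

We apply Lemma~\ref{lem:orth} with two choices of weights. The first shows that a single scale matters only in the presence of dominant packets.

\begin{lemma}\label{lem:one}
For $j\ge10$ and $\eta>0$ there is $C=C(j,\eta,\chi,T)$ such that
\[
 \Big|\int h_j\rho\Big|\le(\eta+C_02^{-j}\tau_0)\|u_0\|^2+C\,\Gamma(u).
\]
\end{lemma}

\begin{proof}
Let $\vartheta(t)=\exp(-\Lambda\dist(t,\supp\chi))$ and $\tilde A_n=\int_\RR\vartheta A_n\dd t$. Take
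\[
 \sigma_c=\tilde A_{c^*},\qquad\sigma=2^{j+4}\max_n\tilde A_n .
\]
For $n\in c$, $n'\in c^\sharp$ and $m\in c^*$ we have $\xi_n+\xi_{n'}=2\xi_m+O(2^j)$. So \eqref{eq:weights} follows from \eqref{eq:A}, an integration by parts in $t$, and $|\vartheta'|\le\Lambda\vartheta$.

Since $I_{c^\sharp}\le\sigma_c$, we have $\sum_c\int I_cI_{c^\sharp}/\sigma_c\lesssim\|u_0\|^2$. With $d_0=\dist(\supp\chi,\{0,T\})>0$, we also have
\[
 \int|h_j|^2\sigma\lesssim2^j\big(\Gamma(u)+\e^{-\Lambda d_0}\|u_0\|^2\big).
\]
Apply Lemma~\ref{lem:orth}, choose $\Lambda$ so large that $\Lambda\e^{-\Lambda d_0/2}$ is small, and use Young's inequality.
\end{proof}

The second choice gives the key estimate: any $N$ scales together cost only $\sqrt{\log N}$, wherever they lie and however large $\lambda$ is.

\begin{proposition}\label{prop:many}
Let $J$ be a set of $N$ integers $j\ge10$. Then
\[
 \sum_{j\in J}\Big|\int h_j\rho\Big|\le
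 \Big(C_\chi\,\varepsilon_J(a)\sqrt{\log(1+N)}+C_0\tau_0\sum_{j\in J}2^{-j}\Big)\|u_0\|^2 .
\]
\end{proposition}

\begin{proof}
\emph{1. Tubes and rectangles.}
Let $e_n=\xi_n/\lambda$. For $r\ge1$ consider the weight
\[
 w_{n,r}(x)=\frac1{\lambda r}\Big\langle\Big(\frac{x\cdot e_n}{\lambda},\frac{x\cdot e_n^\perp}{r}\Big)\Big\rangle^{-3},
\]
which is adapted to a $\lambda\times r$ rectangle and has integral $\approx1$. Put $W_n=w_{n,1}*|u_n(0)|^2$. Then
\[
 |\nabla^k W_n|+|\nabla^k(\xi_n\cdot\nabla)W_n|\lesssim W_n,\qquad\sum_n\int W_n\lesssim\|u_0\|^2 .
\]
We also have $I_n\lesssim W_n$, because $A_n(t,x)\approx A_n(0,x-2t\xi_n)$ and $\int_0^1w(x-2t\xi_n)\dd t\lesssim w_{n,1}(x)$.

For $c\in\cD_i$ fix $n_c\in c$, and put $w_c=w_{n_c,2^i}$ and $\overline W_c=w_c*W_{c^\sharp}$. Quotients $0/0$ are read as $0$ below. We claim that
\begin{equation}\label{eq:cordoba}
 \int W_n\,\frac{W_{c^\sharp}}{\overline W_c}\lesssim\int W_n\qquad(n\in c).
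\end{equation}
This is a weighted form of the two-tube estimate in C\'ordoba's Kakeya argument \cite{Cor}. Both $W_n$ and $\overline W_c$ change by a bounded factor under translation by $s\xi_n$, $|s|\le1$. The same holds for $W_{n'}$ under translation by $s'\xi_{n'}$, $|s'|\le1$. So the left side of \eqref{eq:cordoba} is bounded by a constant times
\[
 \int\frac{W_n(x)}{\overline W_c(x)}\sum_{n'\in c^\sharp}\int_0^1\!\!\int_0^1W_{n'}(x+s\xi_n+s'\xi_{n'})\dd s\dd s'\dd x .
\]
The parallelogram spanned by $\xi_n$ and $\xi_{n'}$ has area $\approx\lambda2^i$, and $w_c\approx(\lambda2^i)^{-1}$ on it. Hence the sum over $n'$ is $\lesssim\overline W_c(x)$, which proves \eqref{eq:cordoba}.

\emph{2. The weights.}
For $j\in J$ and $c\in\cD_j$ put
\[
 \sigma_c=W_{c^*}+\frac1N\sum_{i\in J}\ \sum_{\substack{c'\in\cD_i\\ c'\cap c\ne\emptyset}}\overline W_{c'},
 \qquad
 \sigma=\sum_nW_n+\frac1N\sum_{i\in J}\sum_{c'\in\cD_i}\overline W_{c'} .
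\]
Let $n\in c$ and $n'\in c^\sharp$. If $c'\in\cD_i$ meets $c$, then $\xi_n+\xi_{n'}=2\xi_{n_{c'}}+O(2^{\max(i,j)})$. Differentiating $w_{c'}$ along this vector costs a factor $O(1+2^{\max(i,j)-i})=O(2^j)$. The term $W_{c^*}$ is handled as in Lemma~\ref{lem:one}. So \eqref{eq:weights} holds with $\Lambda=1$.

The majorant $\sigma$ does not depend on $j$. It is essentially constant on unit discs, and $\int\sigma\lesssim\|u_0\|^2$. Therefore
\begin{equation}\label{eq:first}
 \sum_{j\in J}\int|h_j|^2\sigma\lesssim\varepsilon_J(a)^2\|u_0\|^2 .
\end{equation}

\emph{3. The logarithm.}
Fix $n$, and let $c_j\in\cD_j$ be the interval containing $n$. Put $y_j=W_{c_j^\sharp}$ and $z=\frac1N\sum_{i\in J}\overline W_{c_i}$. The sets $c_i^\sharp$ with $i\le j$ lie in $c_j^*$ and have bounded overlap. Hence $\sigma_{c_j}\gtrsim z+\sum_{i\in J,\,i\le j}y_i$. Comparing the sum with an integral, we obtain
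\[
 \sum_{j\in J}\frac{y_j}{\sigma_{c_j}}
 \lesssim\log\Big(1+\frac1z\sum_{j\in J}y_j\Big)
 \le\log\Big(1+N\sum_{j\in J}\frac{y_j}{\overline W_{c_j}}\Big)
 \le\log(1+N^2)+\frac1N\sum_{j\in J}\frac{y_j}{\overline W_{c_j}} .
\]
Multiply by $W_n$, integrate, and sum over $n$. By \eqref{eq:cordoba} and $I_n\lesssim W_n$,
\begin{equation}\label{eq:second}
 \sum_{j\in J}\sum_{c\in\cD_j}\int\frac{I_cI_{c^\sharp}}{\sigma_c}\lesssim\log(1+N)\,\|u_0\|^2 .
\end{equation}
Now sum Lemma~\ref{lem:orth} over $j\in J$, and use Cauchy--Schwarz with \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

\begin{proposition}\label{prop:arc}
Inequality \eqref{eq:obs} holds, uniformly in $\lambda\ge100$, whenever the spectrum of $u_0$ lies in a rotation of the set \eqref{eq:arc}.
\end{proposition}

\begin{proof}
Our assumptions on $a$ are invariant under rotations, so we consider \eqref{eq:arc} itself. Fix $j_0\ge10$ with $C_0\sum_{j>j_0}2^{-j}\le\gamma/8$. Since $\|\varphi(D/2^{j_0})h\|_\infty\lesssim2^{j_0}\ell$, we can then fix $\ell$ so that this norm is at most $\gamma/8$. These choices depend only on $\gamma$. From $a=\bar a+h$ we get
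\[
 \cO(u)\ge\int a\rho\ge\tfrac78\gamma\tau_0\|u_0\|^2-\sum_{j>j_0}\Big|\int h_j\rho\Big| .
\]
By \eqref{eq:R} there is $m_0$ with
\[
 C_\chi\sum_{m>m_0}\varepsilon_{J_m}(a)\sqrt{\log(1+\#J_m)}\le\gamma\tau_0/8 .
\]
Apply Proposition~\ref{prop:many} to the sets $J_m\cap(j_0,\infty)$ with $m>m_0$. Apply Lemma~\ref{lem:one}, with small $\eta$, to the finitely many remaining $j$. This gives
\[
 \tfrac12\gamma\tau_0\|u_0\|^2\le\cO(u)+C\,\Gamma(u),
\]
with $C$ independent of $\lambda$. Proposition~\ref{prop:dominant} completes the proof.
\end{proof}

\subsection{From arcs to the whole plane}

To separate the arcs of one annulus we use a statement of Logvinenko--Sereda type (compare \cite{Kov}). It needs no assumption on the weight.

\begin{lemma}\label{lem:sector}
Let $m\in C_c^\infty(\RR^2)$ and $\eta>0$. There is $C$ such that for all $\lambda>0$, all measurable $b\colon\RR^2\to[0,1]$ and all $f\in L^2$ with spectrum in $B_{2\lambda}$,
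\[
 \int b\,|m(D/\lambda)f|^2\le\eta\|f\|^2+C\int b\,|f|^2 .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. By summing over unit squares and renaming $\eta$, it suffices to prove, for $Q=[0,1]^2$, that
\[
 \int_Qb\,|m(D)f|^2\le\eta\int|f|^2\langle x\rangle^{-4}+C\int_Qb\,|f|^2 .
\]
Suppose that $(b_k,f_k)$ violates this with $C=k$, and normalize $\int|f_k|^2\langle x\rangle^{-4}=1$. The $f_k$ are entire, locally bounded on $\CC^2$, and $O(\langle x\rangle^2)$ on $\RR^2$, all uniformly in $k$. Along a subsequence, $f_k\to f$ and $m(D)f_k\to m(D)f$ locally uniformly, and $b_k\to b$ weak-$*$ in $L^\infty(Q)$. Then $\int_Qb|m(D)f|^2\ge\eta$ and $\int_Qb|f|^2=0$. The first relation gives $b\ne0$. The second then forces the entire function $f$ to vanish identically, which contradicts the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
First let $u_0$ have spectrum in $\{||\xi|-\lambda|\le1\}$ with $\lambda\ge100$. A fixed finite angular partition of unity writes $u_0=\sum_\nu m_\nu(D/\lambda)u_0$, where each piece is covered by Proposition~\ref{prop:arc}. Apply Lemma~\ref{lem:sector} at each time, and absorb the term with $\eta$. This proves \eqref{eq:obs} on such annuli, uniformly in $\lambda$.

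We sum the annuli by a standard localization in energy, as in \cite{BZw}. Choose a real $\psi\in C_c^\infty(-1,1)$ with $\sum_{k\in\ZZ}\psi(\cdot-k)^2=1$. For integers $k\ge k_0\ge100$ let $\mu_k(E)=\psi(\sqrt{E_+}-k)$ and $u^k=\mu_k(|D|^2)u$. Then
\[
 \sum_{k\ge k_0}\mu_k^2\le1,\qquad
 \sum_{k\ge k_0}|\mu_k(E)-\mu_k(E')|^2\lesssim\min\big(1,|E-E'|^2/k_0^2\big).
\]
Let $g$ be the Fourier transform of $\one_{[0,T]}$. Plancherel's theorem in time gives
\[
 2\pi\,\cO(u^k)=\int\big\|a^{1/2}g(\tau+|D|^2)\mu_k(|D|^2)u_0\big\|^2\dd\tau .
\]
Replace the operator $\mu_k(|D|^2)$ by the number $\mu_k(-\tau)$, and bound the difference using $a\le1$. Together with the estimate on annuli, this yields
\[
 \sum_{k\ge k_0}\|u^k(0)\|^2\le C\sum_{k\ge k_0}\cO(u^k)
 \le2C\,\cO(u)+C'\|u_0\|^2\int|g(\tau)|^2\min(1,\tau^2/k_0^2)\dd\tau ,
\]
with $C,C'$ independent of $k_0$. Fix $k_0$ so that the last term is at most $\|u_0\|^2/4$.

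Finally, take $\theta\in C_c^\infty$ equal to one on $B_{k_0+1}$. Then
\[
 \|u_0\|^2\le\|\theta(D)u_0\|^2+\sum_{k\ge k_0}\|u^k(0)\|^2 .
\]
Apply Proposition~\ref{prop:dominant} with this $\theta$ and the single frequency $0$, for which $\Gamma(u)=T\|w\|_{L^1}\|\theta(D)u_0\|^2$. It gives $\|\theta(D)u_0\|^2\le\|u_0\|^2/4+C\,\cO(u)$, and \eqref{eq:obs} follows.
\end{proof}

\section{Thickness is not sufficient in positive characteristic}\label{sec:charp}

On $\KK=\FF_q((X^{-1}))$ we use the absolute value with $|X|=q$. Then $\KK=R\oplus\oo$, where $R=\FF_q[X]$ and $\oo=\{|x|<1\}$. Let $\res x$ be the coefficient of $X^{-1}$ in $x$. Fix a nontrivial additive character $\psi$ of $\FF_q$ and put $e(x)=\psi(\res x)$. The Fourier transform is taken with respect to $e(x\cdot\xi)$, and $U(t)$ is the multiplier $e(t(\xi_1^2+\xi_2^2))$.

We first work in one space dimension, with the multiplier $e(t\xi^2)$ and times $t\in\oo$. The function $\one_\oo$ is its own Fourier transform, and $e(t\xi^2)=1$ for $t,\xi\in\oo$. Hence, for $z=(a,n)\in R^2$,
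\[
 \phi_z(t,x)=e(nx+tn^2)\,\one_\oo(x-a+2tn)
\]
is a solution. These solutions are orthonormal at each time.

Fix $N\ge1$. A \emph{configuration} is a finite $\FF_q$-subspace $\Omega\subset R\times X^NR$ together with a quadratic form $Q\colon\Omega\to\FF_q$. It defines the nonzero solution
\[
 v=\sum_{z\in\Omega}\psi(Q(z))\,\phi_z .
\]
For $t\in\oo$ put
\[
 \Omega_t=\{(a,n)\in\Omega:\ a-2tn\in\oo\},\qquad Q_t(a,n)=Q(a,n)+\res(tn^2).
\]
Let $B_t$ be the polar form of $Q_t$, and let $k(t)$ be the dimension of the radical of $B_t$ restricted to $\Omega_t$. These objects, and $v(t)$, are locally constant in $t$.

\begin{lemma}\label{lem:thin}
The set $\{x:v(t,x)\ne0\}$ has density at most $q^{-k(t)}$ in every ball $x_0+X^{-N}\oo$.
\end{lemma}

\begin{proof}
On $x_0+\oo$, either no packet is present, or there is $z_0\in\Omega$ with
\[
 v(t,x)=\sum_{z=(a,n)\in z_0+\Omega_t}\psi\big(Q_t(z)+\res(nx)\big).
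\]
Let $y=(b,m)$ lie in the radical. Then $Q_t(y)=0$, since $q$ is odd. The substitution $z\mapsto z+y$ gives $v(t,x)=\psi(B_t(z_0,y)+\res(mx))\,v(t,x)$. So $v(t,x)\ne0$ forces the linear functional $y\mapsto B_t(z_0,y)+\res(mx)$ to vanish on the radical.

The map $y\mapsto m$ is injective on $\Omega_t$. For $0\ne m\in X^NR$, the functional $x\mapsto\res(mx)$ is nonzero on $X^{-N}\oo$. Hence $x$ must satisfy $k(t)$ independent affine equations over $\FF_q$ on the given ball.
\end{proof}

We now make $k(t)$ large at most times. The point is that we can try again on any ball of times without disturbing the other times. This is in the spirit of the Venetian blind construction of sets with prescribed projections \cite{Fal}. Kakeya sets over $\KK$ were constructed by Dummit and Hablicsek \cite{DH}, and by a random method by Caruso \cite{Car}.

\begin{lemma}\label{lem:step}
Let $r\ge1$, let $(\Omega,Q)$ be a configuration, and let $I\subset\oo$ be a ball. There is a configuration $(\Omega',Q')$ with $\Omega'\supset\Omega$ and $Q'|_\Omega=Q$ such that
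\begin{enumerate}
\item[(a)] $\Omega'_t=\Omega_t$, and hence $k'(t)=k(t)$, for all $t\in\oo\setminus I$;
\item[(b)] $k'(t)\ge r$ on a subset of $I$ of measure at least $\frac12q^{-3r^2}|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $I=t_0+X^{-d}\oo$ with $d\ge0$. Choose $M\ge N$ larger than the degrees of all coordinates of elements of $\Omega$. For $M+d\le i<M+d+m$, with $m$ large, choose $a_i\in R$ independently and uniformly subject to
\[
 |a_i-2t_0X^i|<q^{i-d}.
\]
Let $\Omega'$ be the direct sum of $\Omega$ and the span of the vectors $(a_i,X^i)$. Given $\Omega'$, choose $Q'$ uniformly among the extensions of $Q$.

\emph{1. Times outside $I$.}
Let $(a,n)\in\Omega'\setminus\Omega$ and $i=\deg n$. Then $a-2tn$ is the sum of a term of absolute value $|t-t_0|q^i\ge q^{i-d}\ge q^M$ and terms of absolute value less than $q^{i-d}$. So $a-2tn\notin\oo$, which proves (a).

\emph{2. New overlaps at times in $I$.}
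Fix $t\in I$. The polynomial parts $p_i$ of $a_i-2tX^i$ are independent, and $p_i$ is uniform among the polynomials of degree less than $i-d$. Suppose that the preceding $p_l$ satisfy exactly $s$ independent linear relations. Their span has dimension $i-M-d-s$, so it contains $p_i$ with probability $q^{-M-s}$. As long as $s<r$, each step thus adds a relation with probability at least $q^{-M-r}$.

For large $m$, independent of $t$, we therefore obtain $r$ relations with probability at least $1/2$. Each relation gives an element of $\Omega_t'$, so in this event $\dim\Omega'_t\ge\dim\Omega_t+r$.

\emph{3. The radical.}
Fix such an $\Omega'$. Since $\Omega'_t\cap\Omega=\Omega_t$, the form $B'_t$ on $\Omega'_t$ is uniform among the symmetric extensions of $B_t|_{\Omega_t}$. Write $\Omega_t'=V\oplus\operatorname{span}(y_1,\dots,y_r)$ with $V\supset\Omega_t$. Condition on $B'_t|_V$, and let $V_0$ be its radical.

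If $\dim V_0\ge2r$, the vectors of $V_0$ orthogonal to all $y_l$ already show that $k'(t)\ge r$. Otherwise, with probability at least $q^{-2r^2}$, all $y_l$ are orthogonal to $V_0$. Subtracting elements of $V$ then makes them orthogonal to $V$. Their Gram matrix is still uniformly distributed, so it vanishes with probability at least $q^{-r^2}$, and again $k'(t)\ge r$.

Thus each $t\in I$ has $k'(t)\ge r$ with probability at least $\frac12q^{-3r^2}$. By Fubini's theorem, some outcome satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
Given $N$, choose $r\geq1$ with $q^{-r}\le\varepsilon/N$. For any configuration, the set $\{t\in\oo:k(t)<r\}$ is a finite disjoint union of balls. Apply Lemma~\ref{lem:step} to these balls one after another. By (a) the steps do not interfere, so the measure of the set is multiplied by at most $1-\frac12q^{-3r^2}$. Starting from $\Omega=\{0\}$ and repeating, we obtain a configuration for which $F=\{t\in\oo:k(t)\ge r\}$ satisfies
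\[
 |\oo\setminus F|\le q^{-2N}/N .
\]

Next we turn time into a space variable. Take $\lambda\in R$ so large that $v(t)$ and $\one_F(t)$ are invariant under shifts of $t$ by $\lambda^{-1}\oo$. Put
\begin{gather*}
 u(t,x)=\phi_{(0,\lambda)}(t,x_1)\,v(t,x_2),\\
 H=\Big\{x\in\KK^2:\ -\frac{x_1}{2\lambda}\in F,\ v\Big(-\frac{x_1}{2\lambda},x_2\Big)\ne0\Big\}.
\end{gather*}
Then $u(t)=U(t)u(0)$ for $t\in\oo$, and $u(t)$ is supported in $H$ for $t\in F$. The set $H$ is compact and open. By Lemma~\ref{lem:thin}, it has density at most $\varepsilon/N$ in every ball $x+X^{-N}\oo^2$.

Rescale by setting $u_N(t,x)=u(X^{-2N}t,X^{-N}x)$ and $H_N=X^NH$. Then $H_N$ has density at most $\varepsilon/N$ in every unit ball, and
\[
 \int_{X^{2N}\oo}\|u_N(t)\|^2_{L^2(\KK^2\setminus H_N)}\dd t
 \le q^{2N}|\oo\setminus F|\,\|u_N(0)\|^2\le\frac{\|u_N(0)\|^2}N .
\]
Translate the pairs $(u_N,H_N)$ so that no unit ball meets two of the sets $H_N$, and let $S=\KK^2\setminus\bigcup_NH_N$. This set is open and has density at least $1-\varepsilon$ in every unit ball. Every ball $I\subset\KK$ lies in $X^{2N}\oo$ for large $N$, so the infimum in the theorem is zero. Finally, each $H_N$ is invariant under small translations and the densities $\varepsilon/N$ tend to zero. Hence $\varpi_S(r)\to0$.
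\end{proof}

\begin{thebibliography}{99}
\bibitem{BJ} N.~Burq and R.~Joly, Exponential decay for the damped wave equation in unbounded domains, \emph{Commun. Contemp. Math.} 18 (2016).
\bibitem{BZhu} N.~Burq and H.~Zhu, Observability of Schr\"odinger propagators on tori in rough settings, preprint, 2025.
\bibitem{BZw} N.~Burq and M.~Zworski, Geometric control in the presence of a black box, \emph{J. Amer. Math. Soc.} 17 (2004).
\bibitem{Car} X.~Caruso, Almost all non-archimedean Kakeya sets have measure zero, \emph{Confluentes Math.} 10 (2018).
\bibitem{Cor} A.~C\'ordoba, The Kakeya maximal function and the spherical summation multipliers, \emph{Amer. J. Math.} 99 (1977).
\bibitem{Dah} B.~Dahlberg, Estimates of harmonic measure, \emph{Arch. Rational Mech. Anal.} 65 (1977).
\bibitem{DH} E.~Dummit and M.~Hablicsek, Kakeya sets over non-archimedean local rings, \emph{Mathematika} 59 (2013).
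\bibitem{EV} M.~Egidi and I.~Veseli\'c, Sharp geometric condition for null-controllability of the heat equation on $\RR^d$ and consistent estimates on the control cost, \emph{Arch. Math.} 111 (2018).
\bibitem{Fal} K.~Falconer, Sets with prescribed projections and Nikodym sets, \emph{Proc. London Math. Soc.} 53 (1986).
\bibitem{Fef} C.~Fefferman, A note on spherical summation multipliers, \emph{Israel J. Math.} 15 (1973).
\bibitem{GK} W.~Green and P.~Kleinhenz, Observability of Schr\"odinger equations in Euclidean space, arXiv:2604.11695.
\bibitem{HWW} S.~Huang, G.~Wang and M.~Wang, Observable sets, potentials and Schr\"odinger equations, \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{JS} B.~Jaye and R.~Sethi, Quantitative uniqueness and rough damping on $\mathbb T^2$, arXiv:2608.27544.
\bibitem{JK} D.~Jerison and C.~Kenig, Hardy spaces, $A_\infty$, and singular integrals on chord-arc domains, \emph{Math. Scand.} 50 (1982).
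\bibitem{Kov} O.~Kovrijkine, Some results related to the Logvinenko--Sereda theorem, \emph{Proc. Amer. Math. Soc.} 129 (2001).
\bibitem{LBM} K.~Le Balc'h and J.~Martin, Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets, arXiv:2304.08050.
\bibitem{LBY} K.~Le Balc'h and J.~Yu, Application of uncertainty principles for decaying densities to the observability of the Schr\"odinger equation, arXiv:2602.18371.
\bibitem{Lions} J.-L.~Lions, Exact controllability, stabilization and perturbations for distributed systems, \emph{SIAM Rev.} 30 (1988).
\bibitem{MPS} J.~Martin and K.~Pravda-Starov, Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations, \emph{J. Evol. Equ.} 21 (2021).
\bibitem{Tau} M.~T\"aufer, Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition, arXiv:2206.10204.
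\bibitem{WWZZ} G.~Wang, M.~Wang, C.~Zhang and Y.~Zhang, Observable set, observability, interpolation inequality and spectral inequality for the heat equation in $\RR^n$, \emph{J. Math. Pures Appl.} 126 (2019).
\bibitem{Wun} J.~Wunsch, Periodic damping gives polynomial energy decay, \emph{Math. Res. Lett.} 24 (2017).
\bibitem{Zyg} A.~Zygmund, On Fourier coefficients and transforms of functions of two variables, \emph{Studia Math.} 50 (1974).
\end{thebibliography}

\end{document}
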